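# Equivariant smoothings of cusps and real Looijenga pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a cusp singularity with an antisymplectic involution has an equivariant smoothing if and only if its dual cycle, with its natural real structure, lies on a real Looijenga pair. We turn this into a finite test on triangulated polygons. The involution may fix curves; only the free case was known before. As a consequence, every index two quotient of a degenerate cusp has a $\mathbb Q$-Gorenstein smoothing. This completes the list of $\mathbb Q$-Gorenstein smoothable semi-log-canonical surface singularities.

## 1. Introduction

This paper treats two smoothing problems from the boundary of the moduli of stable surfaces. One concerns cusps on double covers, and the other concerns non-normal points of index two.

A *cusp* $(X,p)$ is a normal surface germ whose minimal resolution has a cycle of rational curves as exceptional divisor. It has a dual cusp, with cycle $D$. Looijenga [Lo] showed that if $X$ is smoothable, then $D$ is an anticanonical divisor on a smooth rational surface $Y$. Such a $(Y,D)$ is called a *Looijenga pair*. He conjectured the converse, which was proved by Gross–Hacking–Keel [GHK1] and again by Engel [En].

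An involution $\iota$ of $X$ is *antisymplectic* if it acts by $-1$ on a generator of $\omega_X$. Every involution that fixes a curve is antisymplectic, and so is the covering involution of an index one cover. A smoothing over a disc is *equivariant* if $\iota$ extends to the total space and acts trivially on the disc.

For $\iota$ free on $X\setminus p$, Simonetti [Si] found a sufficient condition for an equivariant smoothing and conjectured that it is necessary. Park and Shin [PS] recently proved her conjecture. Actions with fixed curves arise in the work of Akaike–Enokizono–Hattori–Koto on Horikawa surfaces. They point out that no general criterion is known for non-free actions [AEHK, discussion of Question 9.48].

We give a criterion for every antisymplectic involution, and so for every non-free involution. The object that governs the problem is a real structure on $(Y,D)$. Up to four involutions induce the same reflection of $D$, and they need not behave alike (Example 8.1). We work over $\mathbb C$. The paper is laid out as follows.

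In Section 2 we attach discrete data to $(X,\iota)$. The involution induces a reflection of the dual cycle. After blowing up the nodes that it fixes, we write
$$D=\sum_{i\in\mathbb Z/2m}D_i,\qquad D_i^2=-d_i,\qquad d_{-i}=d_i .$$
We call $\langle d_0,\dots,d_m\rangle$ the *dual sequence*, and $0$ and $m$ its *ends*. Each end accounts for $0$, $1$ or $2$ branches of the fixed curve of $\iota$. It is called *free* if it accounts for none.

**Theorem A.** *A cusp with an antisymplectic involution has an equivariant smoothing if and only if there is a Looijenga pair $(Y,D)$ with $D_i^2=-d_i$ and an antiholomorphic involution of $(Y,D)$ such that:*

1. *it acts on the dual graph of $D$ as the reflection $i\mapsto -i$;*
2. *for $j=0,m$, the curve $D_j$ has no real points exactly when the end $j$ is free.*

In Section 3 we decide when such a pair exists. For a polygon with vertices $0,1,2,\dots$ triangulated by diagonals, let $k_i$ be the number of triangles at the vertex $i$. We allow the $2$-gon, with $k_0=k_1=0$.

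**Theorem B.** *The conditions of Theorem A hold if and only if there is a triangulated polygon with $k_i\le d_i$ for $0<i<m$ that satisfies one of the following.*

- **(T)** *It is an $m$-gon with $m\geq2$, the number of free ends is $0$ or $2$, and $2k_0\le d_0+d_m$.*
- **(Q)** *It is an $(m+1)$-gon, $2k_0\le d_0+2$ and $2k_m\le d_m+2$.*
- **(P)** *It is an $(m+1)$-gon and, after possibly reversing the numbering, the end $m$ is not free, $2k_0\le d_0+4$ and $2k_m\le d_m+1$.*

The three cases come from a toric surface, a quadric and the plane. With two free ends, (T) is the condition found in [PS, Theorem II].

In Section 4 we prove necessity in both theorems. In Sections 5 and 6 we prove sufficiency, by building a normal crossing surface with an involution and smoothing it. In Section 7 we pass to non-normal singularities, where there is no obstruction.

**Theorem C.** *Every degenerate cusp with an antisymplectic involution has an equivariant smoothing. In particular, every semi-log-canonical surface singularity of index two whose index one cover is a degenerate cusp has a $\mathbb Q$-Gorenstein smoothing.*

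As far as we know, this was the last class in the classification of Kollár and Shepherd-Barron [KSB] whose smoothability was undecided. In Section 8 we give the resulting list and an example, and we record the sources of our methods.

## 2. Cusps with an involution

### 2.1. The affine model

Let $N\simeq\mathbb Z^2$, let $A\in SL(N)$ have trace $>2$, and let $y_1,y_2$ be eigencoordinates on $N_{\mathbb R}$. Put
$$C=\{y_1,y_2>0\},\qquad C'=\{y_1>0>y_2\}.$$
We orient $N$ so that the pairing $(z,u)=u\wedge z$ is positive on $C\times C'$.

Let $\Gamma$ be generated by the translations $N$ and a map $z\mapsto Az+b$ with $b\in N_{\mathbb R}$. The quotient of $\{z\in N_{\mathbb C}: y_1(\operatorname{Im}z)>0\}$ by $\Gamma$ is compactified by two points $p,p'$. The result is the contracted Inoue–Hirzebruch surface $I$.

Every cusp has the form $(I,p)$, and $(I,p')$ is its dual. The convex sets $H_c=\{\operatorname{Im}z\in C,\ y_1y_2>c\}$ give a basis of punctured neighborhoods of $p$. Unimodular $A$-invariant fans on $C$ and $C'$ give resolutions of $p$ and $p'$ by cycles.

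**Theorem 2.1** ([Lo, III.2]). *The surface $I$ has a universal deformation, and it is semiuniversal for the two germs at $p$ and $p'$. If $p$ is smoothed while $p'$ is kept constant and resolved by a cycle $D$, then the general fiber is a Looijenga pair $(Y,D)$.*

**Lemma 2.2.** *An antisymplectic involution of a cusp is conjugate to one induced by a map $z\mapsto Rz+t$, where $R\in GL(N)$ is a reflection preserving $C$ and $t\in N_{\mathbb R}$.*

*Proof.* Let $G\supset\Gamma$ be the group of all lifts of $1$ and $\iota$ to $H_c$, $c\gg0$. The subgroup $N$ is characteristic in $\Gamma$, so $G$ acts on it by conjugation. This action permutes the meridians of the infinite chain covering the exceptional cycle. These meridians span $C$, so $G$ preserves $C$.

Since $A-1$ is invertible, $H^1(\Gamma,N_{\mathbb R})=\operatorname{Hom}_A(N,N_{\mathbb R})$. The affine action of $\Gamma$ corresponds to the inclusion, which is $G$-invariant. As $H^1(G,N_{\mathbb R})=H^1(\Gamma,N_{\mathbb R})^{G/\Gamma}$, this action extends to a real affine action $\rho$ of $G$.

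For $g\in G\setminus\Gamma$ put $\Phi=\frac12(\mathrm{id}+\rho(g)^{-1}g)$. Then $\Phi h=\rho(h)\Phi$ for all $h\in G$. The sets $H_c$ are convex and $\rho$-invariant, so $\Phi$ descends to a self-map of $(X,p)$ with $\Phi^{-1}(p)=p$. This finite map is the identity on the fundamental group of the aspherical link. It therefore has degree one and is an automorphism.

Finally, $dz_1\wedge dz_2$ generates $\omega_X$. So the linear part of $\rho(g)$ has determinant $-1$ and exchanges the two edges of $C$. ∎

### 2.2. Ends and the dual sequence

The group $G/N$ is infinite dihedral. We call its two conjugacy classes of reflections the *ends*. A reflection is *even* if it is diagonalizable over $\mathbb Z$, and *odd* otherwise.

**Definition 2.3.** The *type* of an end is the number of circles in the torus $N_{\mathbb R}/N$ fixed by the corresponding map $Rz+t$. It is $1$ for odd $R$, and $0$ or $2$ for even $R$. An end of type $0$ is *free*.

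Each fixed circle gives one branch of the fixed curve of $\iota$. On a resolution whose fan contains the axis of $R$, this branch meets the corresponding exceptional curve transversally.

The reflections $-R$ preserve $C'$. Take the lattice points on the boundary of the convex hull of $C'\cap N$. Whenever the axis of some $-R$ passes between two consecutive points, insert their sum. Number the resulting vectors $u_i$ so that $u_0$ and $u_m$ lie on consecutive axes. Then
$$u_{i-1}+u_{i+1}=d_iu_i,\qquad d_{-i}=d_i=d_{i+2m}.$$
This fan resolves $p'$ by the negative definite cycle $D$ of the introduction. An end entry $d_j$ is even exactly when its reflection is even.

**Remark 2.4.** Every symmetric cycle of integers $\ge2$, not all equal to $2$, occurs in this way, with any choice of free ends among the even ones. Indeed, the recurrence determines $C'$ and the two reflections $R_j$. Take $t_j=0$ at a non-free end. At a free end, take $t_j$ to be half of a primitive $R_j$-invariant vector.

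**Lemma 2.5.** *The maps $z\mapsto R\bar z+t$ induce an antiholomorphic involution near $D$. It reflects $D$, and it has no fixed point on $D_j$ ($j=0,m$) exactly when the end $j$ is free.*

*Proof.* Such a map is composed of the complex conjugation $z\mapsto-\bar z$ of the torus $N_{\mathbb C}/N$, the automorphism $-R$ of the fan, and a translation. So it extends over $D$. On the open orbit $N_{\mathbb C}/(N+\mathbb Cu_j)$ of $D_j$ it acts by $\zeta\mapsto\bar\zeta+t$. This has a fixed point exactly when $t\in N+\mathbb Ru_j$. That is also the condition for $Rz+t$ to fix a point of $N_{\mathbb R}/N$. ∎

## 3. Real Looijenga pairs

### 3.1. Admissible sequences

A *marked sequence* is a sequence of integers $\langle d_0,\dots,d_m\rangle$, $m\ge1$, in which some ends with even entries are declared free. It *dominates* another one of the same length and marking if each of its entries is at least as large. A *corner blowup* inserts $1$ between two neighbors. It increases each of them by $2$ if it is an end, and by $1$ otherwise.

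The *seeds* are the following marked sequences.

| Seed | Sequence | Free ends |
|---|---|---|
| T | $\langle k,0,-k\rangle$, $k\in\mathbb Z$ | none or both |
| T′ | $\langle k-2,-k-2\rangle$, $k\in\mathbb Z$ | none or both |
| Q | $\langle-2,-2\rangle$ | any |
| P | $\langle-4,-1\rangle$ or its reverse | at most the even end |

**Definition 3.1.** A marked sequence is *admissible* if it dominates an iterated corner blowup of a seed.

Admissibility is preserved by corner blowups and by increasing entries.

**Lemma 3.2.** *A dual sequence is admissible if and only if it satisfies (T), (Q) or (P). The seed can then be taken to be T, Q or P.*

*Proof.* The seed T′ is not needed. If $m=1$, the dual sequence dominates Q. If $m>1$, the corner blowup $\langle k,1,-k\rangle$ of T′ dominates T.

A corner blowup corresponds to attaching a triangle along a side of a polygon. For Q and P, start from the $2$-gon whose vertices are the two ends. We get every triangulated $(m+1)$-gon, since for $m\geq 2$ some vertex other than $0,m$ lies on a single triangle. The end entries grow by $2k_0$ and $2k_m$, which gives (Q) and (P).

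For T, identify the two ends to one vertex $0$. We get every triangulated $m$-gon, with sequence $\langle k+2a,k_1,\dots,k_{m-1},-k+2b\rangle$, where $a+b=k_0$. So domination implies (T). Conversely, given (T), take $k=d_0-2a$. This is even if the ends are free. ∎

**Proposition 3.3.** *An admissible dual sequence is realized by a real pair as in Theorem A.*

*Proof.* The seeds are realized as follows.

- For T, take $\mathbb P(\mathcal O\oplus L)$ over a real conic, with $L$ real of degree $k$. The conic is chosen without real points if the ends are free. The boundary consists of the two sections and two conjugate fibers.
- For Q, take the quadric $x^2+y^2+z^2=w^2$ with two smooth plane sections $z=aw$, $a\in\mathbb R$. Such a section has real points exactly when $|a|<1$.
- For P, take $\mathbb P^2$ with the conic $x^2+y^2=\pm z^2$ and the line $z=0$.

Now blow up conjugate pairs of nodes, and then conjugate pairs of smooth points of the boundary. At a non-free end, blow up one real point as well if parity requires it. ∎

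### 3.2. Numerical real structures

**Definition 3.4.** A *numerical real structure* on a Looijenga pair consists of a reflection of the cycle $D$, an involutive isometry $\sigma$ of $\operatorname{Pic}Y$, and a set of invariant components declared free. We require that $\sigma$ preserve the closed cone of curves and act on the classes $[D_i]$ by the reflection. We also require, for every $\sigma$-invariant class $x$:

$(\ast)$ If $D_j$ is the only free component, then $x\cdot D_j$ is even. If there are two free components, then the degrees of $x$ on them have the same parity.

Applying $(\ast)$ to a free component shows that its square is even. So blowing up the invariant nodes of $D$ yields a marked sequence.

**Proposition 3.5.** *The marked sequence of a numerical real structure is admissible.*

*Proof.* We use induction on the Picard rank. Since $\sigma$ fixes $K_Y=-D$ and preserves the cone of curves, it permutes the $(-1)$-curves.

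Suppose a $(-1)$-curve $E$ has $E\cdot\sigma E\le0$, and contract $E\cup\sigma E$. No free component is contracted. The numerical real structure descends, with $(\ast)$ checked by pullback. The old sequence is obtained from the new one by increasing an entry, by a corner blowup, or by doing nothing. So induction applies.

Now assume that $E\cdot\sigma E\ge1$ for all $(-1)$-curves. We claim that either $(\operatorname{Pic}Y)^\sigma$ has rank one, or $Y$ has a ruling with invariant fiber class $f$ whose singular fibers all have the form $E+\sigma E$. This is clear in Picard rank $\le2$.

In higher Picard rank, suppose the invariant rank is at least two. By the cone theorem, the invariant part of the cone of curves has an extremal ray spanned by some $f=E+\sigma E$. Extremality gives $f^2\le0$, so $E\cdot\sigma E=1$ and $f$ is a fiber class. For any $(-1)$-curve $E'$ in a fiber, extremality gives $E'+\sigma E'=f$. This proves the claim.

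We will use these iterated corner blowups of seeds:
$$\langle0,1,0\rangle\ \text{(Q)},\qquad\langle-2,1,1\rangle,\ \langle0,1,2,1\rangle\ \text{(P)},\qquad\langle1,1,1,1\rangle,\ \langle1,2,1,2,1\rangle\ \text{(T)}.$$

If $D$ is irreducible, the sequence is $\langle4-K_Y^2,1\rangle$. It dominates P if $K_Y^2\le8$, and it is the seed T′ if $K_Y^2=9$. From now on $D$ is reducible.

*Case of invariant rank one.* The orbits of components give proportional ample classes. Any two orbits therefore meet, so there are at most two. The possibilities are these.

| Boundary | Constraint on the squares $a,b$ | Sequence |
|---|---|---|
| one exchanged pair | $2a+4\le9$ | $\langle1,2-a,1\rangle$ |
| two invariant curves | $ab=4$ | seed P or Q |
| an invariant curve and a pair | $a(2b+2)=4$ | $\langle-1,0,1\rangle$ or $\langle-2,1,1\rangle$ |
| two pairs | $(2a+2)(2b+2)=4$ | $\langle1,1,1,1\rangle$ |

The first sequence dominates $\langle1,0,-1\rangle$, so all are admissible.

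In the remaining cases there is a ruling, say with $n$ singular fibers. A section $S$ and its image $\sigma S$ meet different components of each singular fiber. Hence $(S-\sigma S)^2=-n$, and $n$ is even. Since $D\cdot f=2$, the horizontal part of $D$ is two sections or a bisection.

*Case of two invariant sections.* Here $n=0$. Applying $(\ast)$ to $f$ shows that there are $0$ or $2$ free ends. So the sequence is a seed T or T′.

*Case of two exchanged sections.* At each end the sections meet, or are joined by a smooth fiber, or are joined by a whole singular fiber. The sequence is $\langle\alpha,n/2,\beta\rangle$. Here $\alpha$ is $(1)$, $(0)$ or $(1,2)$ respectively, and $\beta$ is the reverse of one of these.

If $n\ge2$, it dominates $\langle0,1,0\rangle$, $\langle0,1,2,1\rangle$, $\langle1,2,1,0\rangle$ or $\langle1,2,1,2,1\rangle$. If $n=0$, then $\sigma=1$, and $(\ast)$ applied to a section shows that there are $0$ or $2$ free ends. The sequence then dominates the seed $\langle0,0,0\rangle$.

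*Case of a bisection $D_0$.* The rest of $D$ is a whole fiber, and $D_0^2=4-n$. If that fiber is singular, then $n\ge2$ and the sequence $\langle n-4,2,1\rangle$ dominates $\langle-2,1,1\rangle$.

If the fiber is smooth, the sequence is $\langle n-4,0\rangle$. It dominates Q if $n\ge2$, and it dominates P if the fiber is not free. If $n=0$ and the fiber is free, then $(\ast)$ applied to a section shows that both ends are free. Then $\langle-4,0\rangle$ is a seed T′. ∎

### 3.3. The parity condition

**Lemma 3.6.** *Let $\tau$ be a smooth involution of $Y$ preserving $D_0$ and $D_m$. Call $D_j$ free if $\tau$ has no fixed point on it. Then $\sigma=-\tau^*$ satisfies $(\ast)$.*

*Proof.* Let $L$ be a Hermitian line bundle whose class $x$ satisfies $\tau^*x=-x$. Then $\tau$ lifts to an antilinear isometry $\tilde\tau$ of $L$. Since $Y$ is simply connected, $\tilde\tau^2=e^{i\theta}$ for a real function $\theta$. As $\tilde\tau$ commutes with its square, $\theta+\theta\circ\tau$ is a constant in $2\pi\mathbb Z$. Replacing $\tilde\tau$ by $\tilde\tau\circ e^{-i\theta/2}$, we get $\tilde\tau^2=\varepsilon=\pm1$. If $\tau$ has a fixed point, then $\varepsilon=1$.

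On a free component, $\tau$ is conjugate to the antipodal map. Trivialize $L$ on one hemisphere, and use $\tilde\tau$ to trivialize it on the other. The clutching function satisfies $h(-z)=\varepsilon h(z)$. So the degree of $L$ on this component is even exactly when $\varepsilon=1$. ∎

For an antiholomorphic involution $\tau$, the map $-\tau^*$ permutes the classes of curves. By Lemma 3.6 and Proposition 3.5, a real pair as in Theorem A therefore has an admissible sequence. With Lemma 3.2 and Proposition 3.3, this reduces Theorems A and B to one statement: *$(X,\iota)$ is equivariantly smoothable if and only if its dual sequence is admissible.*

## 4. Necessity of the criterion

**Proposition 4.1.** *If $(X,\iota)$ has an equivariant smoothing, then its dual sequence is admissible.*

*Proof.* Let $Rz+t$ induce $\iota$, and scale the coordinates so that $R$ exchanges $y_1$ and $y_2$. On the cover of $I\setminus\{p,p'\}$ use the coordinates $\theta=\operatorname{Re}z$, $s=y_1>0$ and $q=y_1y_2$. Choose a positive smooth function $g$ with $g(q)=|q|$ for $|q|\ge1$. The map
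$$(\theta,s,q)\longmapsto(R\theta+t,\ g(q)/s,\ q)$$
normalizes $\Gamma$, and its square lies in $N$. It equals $Rz+t$ for $q\ge1$ and $R\bar z+t$ for $q\le-1$. Thus it joins $\iota$ to the involution of Lemma 2.5.

Globalize the smoothing by Theorem 2.1, and let $(Y,D)$ be a nearby fiber. For $c\gg0$, trivialize the family smoothly and equivariantly along a collar of the level $q=c$. Extend this trivialization over the compact part $\{q\le c\}\cup D$, keeping the product structure near $D$. The involution above and the involution of the Milnor fiber then glue to a smooth orientation-preserving involution $\tau$ of $Y$.

Put $\sigma=-\tau^*$. Then $\sigma[D_i]=[D_{-i}]$, and $(\ast)$ holds by Lemmas 2.5 and 3.6. Deform $(Y,D)$ to a pair with no $(-2)$-curves disjoint from $D$ [GHK2], carrying $\tau$ along. By Proposition 3.5, it suffices to show that $\sigma$ now preserves the cone of curves.

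We use the following consequence of [LL, Theorem 3]. On a rational surface, a class $e$ with $e^2=K\cdot e=-1$ that is represented by a smoothly embedded sphere has positive degree for every Kähler class.

This applies to $e=\sigma E$ for a $(-1)$-curve $E$. So $K_Y-e$ is not effective, and Riemann–Roch shows that $e$ is effective. Every negative curve is a $(-1)$-curve or a component of $D$. Hence $\sigma$ takes negative curves to effective classes.

The Picard rank is at least $3$, so $Y$ has a ruling with a singular fiber and a negative section. Some effective divisor of positive square is therefore supported on negative curves. It follows that $\sigma$ preserves the positive cone containing the ample classes. That cone and the negative curves generate the closed cone of curves. ∎

## 5. An integral-affine sphere with a reflection

In this section and the next, the dual sequence of $(X,\iota)$ is admissible.

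### 5.1. Fans and types

At a point of an integral-affine surface, a *fan* is a subdivision of a neighborhood into unimodular cones. Its primitive vectors satisfy $w_{j-1}+w_{j+1}=e_jw_j$ in a chart along the $j$-th ray. The numbers $e_j$ determine the affine germ. A Looijenga pair *has this fan* if its boundary curves have squares $-e_j$.

Fans at regular points belong to toric pairs. A *focus-focus point* is the vertex of the fan of a toric pair blown up at one smooth point of its boundary. Every fan at such a point belongs to a Looijenga pair, as one sees by passing through a common refinement. It satisfies $\sum(e_j-3)=-11$.

Suppose a holomorphic involution of a pair reflects the boundary cycle. On an invariant component it has two fixed points. Each is either isolated or lies on a fixed curve. The *type* of the component is the number of points of the second kind. On a resolution of $X$ this agrees with Definition 2.3.

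**Proposition 5.1.** *There is an integral-affine sphere $B$, triangulated by unimodular lattice triangles, with a reflection whose fixed circle, the equator, is a full subcomplex. It has the following properties.*

1. *Near one equatorial vertex $o$, it is equivariantly isomorphic to $C/\langle A\rangle$ near its apex.*
2. *All other vertices are regular or focus-focus.*
3. *The equatorial edges carry types, and the two edges at $o$ carry the types of the ends.*
4. *The fan at each equatorial vertex other than $o$ belongs to a Looijenga pair with an involution that induces the reflection and the given types.*

### 5.2. Construction of the sphere

We first build a compact integral-affine disc $B_0$ with rational gluing data, straight edges and unimodular convex corners. It will have a reflection, and its inner normals will satisfy $u_{i-1}+u_{i+1}=d_iu_i$.

*The seeds.* For T, take a moment trapezoid for the fan $(0,1),(1,0),(0,-1),(-1,k)$. The reflection exchanges its two fiber edges.

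For P put $n=1$, and for Q put $n=2$. Take the triangle with vertices $(0,0),(n,0),(0,2)$. Divide its base into intervals numbered $0,\dots,n$ from the left. Double the triangle along the base so that, along the $j$-th interval, the reflection is
$$(x,y)\mapsto(x+jy,-y).$$
The other two sides have anti-invariant directions, so they continue straight into their mirror images. Computing with the normals gives $\langle-4,-1\rangle$ for $n=1$ and $\langle-2,-2\rangle$ for $n=2$.

We call the division points of the base *break points*. At the first one, take the rays $(1,0)$, $(0,1)$, $(-1,0)$ and the mirror image of $(0,1)$. Their numbers are $(1,0,0,0)$, so this point is focus-focus. For $n=2$, the symmetry $(x,y)\mapsto(2-x-y,y)$ gives the same fan at the second break point.

*The blowups.* Realize the corner blowups by cutting off mirror pairs of corners.

To increase $d_i$ by one, use Symington's surgery [Sy, En]. Remove a small triangle with base on the $i$-th edge, whose lattice height equals the lattice length of its base. Glue its other two sides by the shear that fixes the direction of the edge. The apex becomes a focus-focus point whose invariant line is parallel to the edge.

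We do these surgeries in mirror pairs. At a non-free end, parity may require one more. We do it with a symmetric triangle and call its apex a *surgery point*. This completes $B_0$.

*The cap.* Let $\ell_i>0$ be the lattice lengths of the edges of $B_0$. Since $D$ is negative definite, the periodic system
$$d_ia_i-a_{i-1}-a_{i+1}=\ell_i$$
has a unique solution. It is positive, rational and symmetric. With $u_i\in C'$ as in Section 2.2, put
$$\Pi=\{y\in N_{\mathbb R}:(y,u_i)\ge a_i\text{ for all }i\}\subset C .$$
The piecewise linear function with values $a_i$ is strictly concave. So the $i$-th edge of $\Pi$ has normal $u_i$ and length $\ell_i$. Each ray of $C$ meets $\partial\Pi$ once. Also $\Pi$ is invariant under every $R$, because $(Ry,-Ru)=(y,u)$.

The boundary collars of $B_0$ and $\Pi/\langle A\rangle$ are therefore equivariantly isomorphic. Set
$$B=B_0\ \cup\ (C\setminus\operatorname{int}\Pi)/\langle A\rangle\ \cup\ \{o\}.$$

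Triangulate one hemisphere with rational vertices, including all singular points, so that the equator is a full subcomplex. Rescale to make all data integral, subdivide using all lattice points, and reflect. This gives (1) and (2).

### 5.3. Involutions along the equator

Give an equatorial edge type $1$ if the reflection along it is odd. Give it type $0$ if it is joined to a free end by an arc of the equator with no singular point in its interior. Give all other edges type $2$.

Then (3) holds. Indeed, the seed T never has exactly one free end, and for P and Q a break point separates the ends. Moreover, no edge of type $0$ touches a surgery point.

For (4), it suffices to treat one invariant fan containing the two equatorial rays at each vertex. Any other is reached by mirror pairs of corner blowups and blowdowns, and these do not change the types.

*Regular points.* Take the toric pair with an involution $Rz+t$. The types are $(1,1)$ for odd $R$. For even $R$ we can choose $(2,2)$ or $(0,0)$.

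*Break points.* Take $\mathbb P^1\times\mathbb P^1$ with its toric boundary and the involution $(x,y)\mapsto(\pm x,1/y)$. Blow up the fixed point $(0,1)$. The fan is $(1,0,0,0)$, and the types are $(1,2)$ or $(1,0)$ according to the sign.

*Surgery points.* The reflections on the two sides of the invariant line differ by a simple shear, so one is even and one is odd. Take the axis ray on the even side and the two rays of the line. On the odd side take two exchanged rays spanning a unimodular cone. The numbers are $(0,c,1,1,c)$, and $\sum(e_j-3)=-11$ gives $c=1$.

Now take $\mathbb P^1\times\mathbb P^1$ with the involution $x\leftrightarrow y$ and the boundary
$$\{xy=1\}+\{x=\infty\}+\{y=\infty\}.$$
Blowing up $(0,\infty)$ and $(\infty,0)$ gives this fan. Blowing up $(\infty,\infty)$ adds the second equatorial ray. The types are $(2,1)$.

This proves Proposition 5.1. ∎

## 6. Construction of the smoothing

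### 6.1. The central fiber

Take an invariant Stein representative of $X$, and let $V_o$ be its resolution given by the fan at $o$. For every other vertex $j$, take a Looijenga pair $(V_j,\partial V_j)$ with the fan at $j$. Use the same pair at mirror vertices, and the pairs of Section 5.3 on the equator.

An edge $jk$ gives curves $D_{jk}\subset V_j$ and $D_{kj}\subset V_k$. Since the adjacent triangles are unimodular, $D_{jk}^2+D_{kj}^2=-2$. Glue these curves, matching nodes according to the triangles, and use mirror gluings on mirror edges.

On an equatorial edge there are two equivariant gluings, which match the fixed points in the two possible ways. The types agree, so we can match isolated fixed points with isolated ones.

We obtain a simple normal crossing surface $Z_0$ with an involution $\iota$ and dual complex $B$. Let $\Sigma$ be its singular curve. The line bundle $T^1=\mathcal Ext^1(\Omega_{Z_0},\mathcal O_{Z_0})$ on $\Sigma$ has degree zero on every component [Fr].

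**Proposition 6.1.** *The gluings can be chosen so that $T^1$ has a nowhere vanishing invariant section.*

*Proof.* The cycles $\partial V_k$ with $k\ne o$ form a basis of $H_1(\Sigma,\mathbb Z)$. So $T^1$ is trivial once it is trivial on each of them.

Let $k$ be equatorial. At a fixed point of $\partial V_k$, the fiber of $T^1$ is the tensor product of two normal lines. By our matching, $\iota$ acts on them by the same sign, so it acts trivially on the fiber. Trivialize $T^1$ on half of $\partial V_k$, including both invariant components. This section is invariant on those two components. It therefore glues with its mirror image to a trivialization on $\partial V_k$.

By symmetry, it remains to treat the set $J$ of vertices in the open upper hemisphere. Consider a collection $L$ of line bundles on the $V_j$ whose degrees agree on the double curves. The obstruction to gluing it is a class $\psi(L)\in H^2(B,\mathbb C^*)=\mathbb C^*$. Rescaling the gluing along an edge $e$ by $\lambda$ multiplies $\psi(L)$ by $\lambda^{\pm\deg_eL}$, with a sign independent of $L$.

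Let $L^k$ be $\mathcal O(-\partial V_k)$ on $V_k$, let it be $\mathcal O(D_{jk})$ on each neighbor $V_j$, and let it be trivial elsewhere. It glues uniquely on the union of the components other than $V_k$. Its two restrictions to $\partial V_k$ then differ by $T^1$. Hence $\psi(L^k)=1$ exactly when $T^1|_{\partial V_k}$ is trivial.

Varying the gluings on the non-equatorial upper edges changes $(\psi(L^k))_{k\in J}$ through a homomorphism of tori. We show that it is injective on characters, hence surjective.

Suppose $\bigotimes_{k\in J}(L^k)^{c_k}$ has degree zero on all these edges, and put $c_k=0$ on the equator. On $V_o$, the divisor $\sum c_kD_{ok}$ has degree zero on each curve in its support. By negative definiteness, $c_k=0$ for all neighbors of $o$.

If $c$ vanishes on a triangle, then the degree on a non-equatorial side equals the value of $c$ at the vertex across that side. Passing from triangle to triangle gives $c=0$.

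So we can make $T^1$ trivial. A trivializing section is invariant, because $\iota$ acts trivially on the fiber at a fixed point. ∎

### 6.2. The formal smoothing

A trivialization of $T^1$ determines a semistable log structure on $Z_0$ over the standard log point, up to unique isomorphism [KN, Ka]. So $\iota$ acts on this log space. Its log tangent sheaf $\Theta$ is locally free and restricts to $T_{V_j}(-\log\partial V_j)$. Let $f\colon Z_0\to X$ contract the union $W$ of the compact components.

**Lemma 6.2.** *One has $H^2(Z_0,\Theta)=0$ and $Rf_*\mathcal O_{Z_0}=\mathcal O_X$.*

*Proof.* Order the components, starting with $V_o$, so that each later one meets an earlier one. Then $\Theta$ has a filtration with quotients $\Theta|_{V_j}(-F_j)$, where $F_j$ is the intersection of $V_j$ with the later components. On $V_o$, every coherent sheaf has $H^2=0$.

For $j\ne o$, the dual of $H^2$ is the space of logarithmic one-forms vanishing along the nonempty curve $\partial V_j-F_j$. The residues of a logarithmic form satisfy $r_{i-1}+r_{i+1}=e_ir_i$. Vanishing at a node kills two consecutive residues, hence all of them. The form is then regular on a rational surface, so it is zero.

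For the second claim use the sequence
$$0\to\omega_{V_o}=\mathcal O_{V_o}(-\partial V_o)\to\mathcal O_{Z_0}\to\mathcal O_W\to0 .$$
The first term has direct image $\mathfrak m_p$, and no higher direct images by Grauert–Riemenschneider. The strata of $W$ are rational and its dual complex is contractible, so $R\Gamma(\mathcal O_W)=\mathbb C$. ∎

The obstructions to lifting a log smooth space lie in $H^2(\Theta)$ [Ka]. The obstructions to lifting it equivariantly lie in the invariant part. So we get compatible equivariant liftings $Z_n$ over $\mathbb C[t]/t^{n+1}$, with local equations $xy=t$ or $xyz=t$ along $\Sigma$.

By Lemma 6.2, the sheaves $f_*\mathcal O_{Z_n}$ define an equivariant formal deformation $(X_n)$ of $X$, as in [Wa].

### 6.3. Convergence

We use two standard results.

(a) An isolated singularity with a finite group action has an equivariant semiuniversal deformation. Every equivariant deformation is induced from it by an equivariant map (see [Ri]).

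(b) Let $f$ be a morphism of connected compact complex spaces with $f_*\mathcal O=\mathcal O$ and $R^1f_*\mathcal O=0$. Then there is a morphism of Kuranishi spaces, covered by a morphism of the families that extends $f$ [KM, 11.4].

Let $S$ be the base given by (a) for $X$. By Theorem 2.1, we may identify it with the subspace of $\operatorname{Def}(I)$ over which $p'$ is constant.

**Lemma 6.3.** *There is an analytic arc in the fixed locus $S^\iota$ whose general fiber has only Du Val singularities.*

*Proof.* The deformation $(X_n)$ is induced by a formal arc $\alpha$ in $S^\iota$. This arc also gives a formal deformation $(I_n)$ of $I$. Replace $X_n$ by $Z_n$ in $I_n$. We get a formal deformation of a compact surface $\bar Z_0$, induced by a formal arc $\beta$ in $\operatorname{Def}(\bar Z_0)$.

Let $F\colon\operatorname{Def}(\bar Z_0)\to\operatorname{Def}(I)$ be given by (b). By flatness, the equality $Rf_*\mathcal O=\mathcal O$ persists in the families and commutes with base change. So $F\beta$ induces $(I_n)$, and universality gives $F\beta=\alpha$.

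By Artin approximation [Ar], there is a convergent arc $\beta'\equiv\beta\pmod{t^2}$ with $F\beta'\subset S^\iota$. The local equations modulo $t^2$ show that its total space is smooth along $\Sigma$. Its general fiber $\bar Z_t$ is therefore smooth away from $p'$.

Away from $p'$, the map $\bar Z_t\to I_t$ is thus a resolution with no higher direct images of $\mathcal O$. The singularities of $I_t$ near $p$ are rational and Gorenstein, hence Du Val. ∎

**Lemma 6.4.** *A Du Val singularity with an involution has an equivariant smoothing.*

*Proof.* Embed it in $\mathbb C^3$ with a linear action and a semi-invariant equation $h$. If $h$ is invariant, use $h=\epsilon$.

Otherwise $h$ vanishes on the fixed subspace, which must then have dimension $\le1$. Use $h+l=0$, where $l$ is a small general anti-invariant linear form. This surface is smooth off the fixed subspace by Sard's theorem. Along the fixed subspace, $dh$ takes values in the space of anti-invariant forms, which has dimension $\ge2$. So $dh+l\neq0$ there for general $l$. ∎

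*Proof of Theorems A and B.* Let $s\ne0$ be a point near $0$ on the arc of Lemma 6.3. By openness of versality, the equivariant map from $(S,s)$ to the product of the semiuniversal bases of the Du Val points is a submersion. It is therefore a submersion on fixed loci.

Exchanged Du Val points can be smoothed in pairs, and fixed ones by Lemma 6.4. So $s$ is a limit of points of $S^\iota$ with smooth fiber, and hence so is $0$. The curve selection lemma gives an equivariant smoothing. Together with Proposition 4.1 and the reduction at the end of Section 3, this proves both theorems. ∎

## 7. Degenerate cusps

A degenerate cusp $X^0$ is a cycle of affine toric surface germs, with each boundary branch glued to a branch of the next germ [SB, KSB]. An involution is antisymplectic exactly when it reflects this cycle. We will realize $X^0$ as the associated graded of an equivariantly smoothable cusp.

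### 7.1. Discrete data

Each end of the reflection is an invariant double curve or an invariant component of the normalization. An invariant double curve has type $2$ if $\iota$ fixes it pointwise, and type $0$ otherwise.

On an invariant component $\mathbb C^2/\mu_n$, lift $\iota$ to $\mathbb C^2$ and linearize the resulting finite group by averaging. This preserves the union of the axes, so $\iota$ becomes a toric involution $Rz+t$. Its type is given by Definition 2.3. Together with $R$, the type determines it up to conjugation by the torus.

**Lemma 7.1.** *The pair $(X^0,\iota)$ is determined by its cycle of toric germs, the reflection, and the two types.*

*Proof.* Given two such pairs, choose an equivariant identification of their double curves. We must extend it over the components.

Any two automorphisms of the boundary branches of $\mathbb C^2/\mu_n$ extend, by a map of the form $(x\,a(x^n),\,y\,b(y^n))$. This handles the components exchanged by $\iota$.

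On an invariant component, write the lift of $\iota$ as $(x,y)\mapsto(\alpha y,\beta x)$, where $(\alpha\beta)^n=1$. For $\phi(x)=x\,a(x^n)$, the extension $(\phi(x),\alpha^{-1}\phi(\alpha y))$ commutes with this lift. ∎

### 7.2. A smoothable cusp that degenerates to $X^0$

Write the components as $\operatorname{Spec}\mathbb C[C_j\cap\mathbb Z^2]$. The minimal unimodular subdivision of each cone $C_j$ gives a chain of integers $\ge2$, possibly empty. Join these chains in a cycle, inserting a large even integer $M$ for each double curve. By Remark 2.4, this is the dual cycle of a cusp $(X,\iota)$ with the same two types as $X^0$.

**Lemma 7.2.** *For $M\gg0$, the cusp $(X,\iota)$ is equivariantly smoothable.*

*Proof.* We check Theorem B. For $m=1$, condition (Q) holds, so let $m\ge2$. Interior entries are $\ge2$. An end entry is either $\ge2$, or equals $1$ and has a neighbor $\ge3$. Some $d_i$ is at least $M$, and $m$ does not depend on $M$.

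If $i$ is an end, or if both end entries are $\ge2$, draw all diagonals from $i$ in the $(m+1)$-gon. This gives (Q).

Otherwise $i$ is interior. If exactly one end entry is $1$, say $d_m$, cut off the triangle at $m$ and triangulate the rest from $i$. This gives (P). If both end entries are $1$, do the same at the vertex $0$ of the $m$-gon, or take the $2$-gon when $m=2$. This gives (T). ∎

**Lemma 7.3.** *For $M\gg0$, the ring $\mathcal O_{X,p}$ has an invariant filtration whose associated graded ring defines $(X^0,\iota)$.*

*Proof.* The rays corresponding to double curves cut $C'$ into copies of the cones $C_j$. Let $\varphi$ be linear on these cones, with the same positive value on the generators of all these rays. Scale it to be integral.

The values of $\varphi$ on the $u_i$ do not depend on $M$. So for large $M$ we have $\varphi(u_{i-1})+\varphi(u_{i+1})<d_i\varphi(u_i)$ at each of these rays. Hence
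$$\varphi(u+u')\ge\varphi(u)+\varphi(u'),$$
with equality exactly when $u$ and $u'$ lie in one cone.

Functions on $X$ are $\Gamma$-invariant Fourier series in the characters $e^{2\pi i(z,u)}$, where $u=0$ or $u\in C'\cap N$. Each orbit sum converges. Filter by the minimum of $\varphi$ on the support.

In the graded ring, two characters multiply as usual if they lie in one cone, and to zero otherwise. So this is the ring of a cycle of toric surfaces with cones $C_j$. The involution acts by the maps $Rz+t$, which have the prescribed types. Lemma 7.1 finishes the proof. ∎

*Proof of Theorem C.* The filtration is defined by finitely many divisorial valuations, so it induces the $\mathfrak m_p$-adic topology. Choose $\iota$-eigenfunctions $x_i$ whose initial forms generate the graded ring, and let $w_i>0$ be their weights. They embed $X$ in an affine space, and $X^0$ is cut out by the weighted initial ideal.

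Choose equations $h_j$ of $X$ whose initial forms, of degrees $\delta_j$, generate this ideal. Embed the smoothing of Lemma 7.2 equivariantly, and lift the $h_j$ to equations $H_j(x,t)$ for it. For $\nu\gg0$, consider the family over the $s$-disc given by
$$s^{-\delta_j}H_j(s^{w_1}x_1,s^{w_2}x_2,\dots,\,s^\nu)=0 .$$

Its central fiber is $X^0$. Each of the finitely many generating relations among the initial forms lifts to a relation among the $h_j$, and then among the $H_j$. If $\nu$ exceeds the degrees of these relations, they lift to the new family, so it is flat.

For $s\ne0$, the fiber is equivariantly isomorphic to an open subset of a smooth fiber of the original smoothing. The total space is the closure of these fibers, so it is invariant. This proves the first statement.

Now let $X^0$ be an index one cover of degree two, so that $\iota$ is antisymplectic and free off the origin. Then $\iota$ has finitely many fixed points on a nearby smooth fiber. It is antisymplectic there, so every fixed point would lie on a fixed curve. Hence it acts freely on that fiber, and the quotient family is a $\mathbb Q$-Gorenstein smoothing. ∎

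## 8. Consequences and related work

### 8.1. Smoothable semi-log-canonical singularities

Semi-log-canonical surface singularities are classified in [KSB, §4]. Theorem C supplies the last line of the following table. The notation for quotients of simple elliptic singularities is that of [Pr].

| Class | $\mathbb Q$-Gorenstein smoothable members | Reference |
|---|---|---|
| quotient singularities | Du Val points and $\frac1{dn^2}(1,dna-1)$, $\gcd(a,n)=1$ | [KSB] |
| non-normal semi-log-terminal | the pinch point and $(xy=0)\subset\frac1r(1,-1,a)$, $\gcd(a,r)=1$ | [KSB] |
| simple elliptic | degree $\le9$ | [Pi] |
| their quotients of index $>1$ | $[n;[2]^4]$, $n\le6$; $[n;[3]^3]$, $n\le4$; $[n;[2],[4]^2]$, $n\le3$; $[2;[2],[3],[6]]$ | [Pr] |
| cusps | dual cycle lies on a Looijenga pair | [Lo, GHK1, En] |
| their quotients of index $2$ | Theorem B with two free ends | [Si, PS] |
| degenerate cusps | all | [St] |
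| their quotients of index $2$ | all | Theorem C |

### 8.2. Dependence on the fixed curve

**Example 8.1.** The cusp with cycle $(4,10)$ has four involutions with dual sequence $\langle2,3,2,2,2,2\rangle$, one for each choice of free ends. The pentagon with $k=(1,3,1,2,2)$ satisfies the inequalities in (T). So the involutions with no fixed branch and with four fixed branches are equivariantly smoothable.

For the other two involutions we need a hexagon. Up to symmetry, its sequence $k$ is
$$(4,1,2,2,2,1),\qquad(1,2,3,1,2,3)\qquad\text{or}\qquad(1,3,1,3,1,3).$$
Conditions (Q) and (P) allow no entry $4$. They allow an entry $3$ only at the vertex $1$ and at one end, and these two vertices are not opposite. So the two involutions with two fixed branches have no equivariant smoothing.

### 8.3. Earlier work and methods

For free involutions, the smooth involution $\tau$ of Section 4 was constructed by Park and Shin [PS, §3.1]. They then use the Torelli theorem to produce a holomorphic involution. We use instead the parity condition $(\ast)$ and the minimal model argument familiar from real and equivariant rational surfaces. Simonetti obtains her smoothings from the mirror family of [GHK1]. Our proofs do not rely on [PS] or [Si].

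Smoothing a cusp through a normal crossing surface is the method of Friedman and Miranda [FM]. The sphere built from a polygon by surgeries and a cap is Engel's [En], developed further in [EF]. Spheres with an equator were used for K3 surfaces with an involution in [AET], and the gluing invariant $\psi$ is treated in [AE]. Sections 5 and 6 add the types along the equator, which let us prescribe the involution on the cusp.

We have not treated groups of order greater than two. Finite groups that act holomorphically on the Inoue–Hirzebruch surface are studied by Jiang [Ji]. An antisymplectic involution of a cusp does not extend holomorphically to that surface.

## References

[AE] V. Alexeev, P. Engel, *Compact moduli of K3 surfaces*, Ann. of Math. 198 (2023).

[AEHK] H. Akaike, M. Enokizono, M. Hattori, Y. Koto, *Normal stable degenerations of Noether–Horikawa surfaces*, arXiv:2507.17633.

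[AET] V. Alexeev, P. Engel, A. Thompson, *Stable pair compactification of moduli of K3 surfaces of degree 2*, J. reine angew. Math. 799 (2023).

[Ar] M. Artin, *On the solutions of analytic equations*, Invent. Math. 5 (1968).

[EF] P. Engel, R. Friedman, *Smoothings and rational double point adjacencies for cusp singularities*, J. Differential Geom. 118 (2021).

[En] P. Engel, *Looijenga's conjecture via integral-affine geometry*, J. Differential Geom. 109 (2018).

[FM] R. Friedman, R. Miranda, *Smoothing cusp singularities of small length*, Math. Ann. 263 (1983).

[Fr] R. Friedman, *Global smoothings of varieties with normal crossings*, Ann. of Math. 118 (1983).

[GHK1] M. Gross, P. Hacking, S. Keel, *Mirror symmetry for log Calabi–Yau surfaces I*, Publ. Math. IHÉS 122 (2015).

[GHK2] M. Gross, P. Hacking, S. Keel, *Moduli of surfaces with an anti-canonical cycle*, Compos. Math. 151 (2015).

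[Ji] Y. Jiang, *Equivariant smoothing of cusp singularities*, arXiv:2302.00637.

[Ka] F. Kato, *Log smooth deformation theory*, Tohoku Math. J. 48 (1996).

[KM] J. Kollár, S. Mori, *Classification of three-dimensional flips*, J. Amer. Math. Soc. 5 (1992).

[KN] Y. Kawamata, Y. Namikawa, *Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi–Yau varieties*, Invent. Math. 118 (1994).

[KSB] J. Kollár, N. Shepherd-Barron, *Threefolds and deformations of surface singularities*, Invent. Math. 91 (1988).

[LL] T.-J. Li, A.-K. Liu, *Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$*, J. Differential Geom. 58 (2001).

[Lo] E. Looijenga, *Rational surfaces with an anti-canonical cycle*, Ann. of Math. 114 (1981).

[Pi] H. Pinkham, *Deformations of algebraic varieties with $G_m$ action*, Astérisque 20 (1974).

[Pr] Yu. Prokhorov, *Log canonical degenerations of del Pezzo surfaces in $\mathbb Q$-Gorenstein families*, Kyoto J. Math. 59 (2019).

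[PS] H. Park, D. Shin, *$\mathbb Q$-Gorenstein smoothings of quotient-cusp singularities*, arXiv:2612.16028.

[Ri] D. S. Rim, *Equivariant $G$-structure on versal deformations*, Trans. Amer. Math. Soc. 257 (1980).

[SB] N. Shepherd-Barron, *Degenerations with numerically effective canonical divisor*, in: The birational geometry of degenerations, Birkhäuser, 1983.

[Si] A. Simonetti, *$\mathbb Z/2\mathbb Z$-equivariant smoothings of cusp singularities*, Trans. Amer. Math. Soc. (2026), arXiv:2201.02871.

[St] J. Stevens, *Degenerations of elliptic curves and equations for cusp singularities*, Math. Ann. 311 (1998).

[Sy] M. Symington, *Four dimensions from two in symplectic topology*, Proc. Sympos. Pure Math. 71 (2003).

[Wa] J. Wahl, *Equisingular deformations of normal surface singularities, I*, Ann. of Math. 104 (1976).
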